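\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\gG}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}

\title{Coarsening, aging and persistence in the Glauber dynamics of the random field Ising chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Glauber dynamics of the Ising chain with coupling $J$ and a centered IID field of variance $\vartheta^2$, started from independent spins. We prove the description predicted by Fisher, Le Doussal and Monthus: at time $t$ the domain walls sit at the extrema of depth $\min(\log t,4J)$ of the random walk generated by the field. We obtain their growth law, their aging function and their three persistence exponents, the latter with bounds that are sharp up to constants. We also find the next term of the growth law: before equilibrium is reached, the density of walls is $4\vartheta^2/(\log t+(\varphi+o(1))\log\log t)^2$, where $\varphi$ is the golden mean.
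\\[.3cm]\textbf{AMS subject classifications:} 60K35, 60K37, 82C44, 82C20.
\\[.3cm]\textbf{Keywords:} random field Ising chain, Glauber dynamics, strong disorder renormalization, aging, persistence
\end{abstract}

\section{Introduction}

\subsection{Overview}

Throughout, $\mu$ is a probability measure on $\R$ with
\begin{equation}\label{eq:mu}
\int x\,d\mu=0,\qquad \vartheta^2:=\int x^2\,d\mu>0,\qquad \int e^{c|x|}\,d\mu<\infty\quad\text{for all }c>0 .
\end{equation}
This covers Gaussian laws and bounded laws, with or without atoms. Let $(h_v)_{v\in\Z}$ be IID with law $\mu$, and define the walk $V$ on $\Z$ by
\[
V_0=0,\qquad V_x-V_{x-1}=2h_x .
\]
The random field Ising chain (RFIC) gives to $\sigma\in\{-1,+1\}^\Z$ the formal weight $\exp(J\sum_v\sigma(v)\sigma(v+1)+\sum_vh_v\sigma(v))$.

Its equilibrium at large $J$ is well understood. Typical configurations change sign near the $4J$-extrema of $V$ \cite{CGHa,CGHb}, and the free energy density exceeds $J$ by about $\vartheta^2/(2J+\kappa)$ \cite{CGGH,Co}. This picture is due to Fisher, Le Doussal and Monthus \cite{FLM98,FLM01}, for whom it is the last stage of a dynamical process. They run the Glauber dynamics from a disordered configuration. The two types of domain walls then perform Sinai walks in opposite potentials, and annihilate when they meet. A strong disorder renormalization argument led them to predict that at time $t$ the walls occupy the $\gG$-extrema of $V$, where
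\begin{equation}\label{eq:Gamma}
\gG=\gG(t):=\min(\log t,\,4J).
\end{equation}

Our first main result is a proof of this prediction (Theorem \ref{th:config}) and of the resulting laws for growth, aging and persistence (Theorems \ref{th:scaling} and \ref{th:pers}, Corollary \ref{cor:aging}).

Our second main result (Theorem \ref{th:second}) goes one order beyond \eqref{eq:Gamma}. It reflects the fact that a domain protected by an energy barrier $H$ typically lives for a time $e^HH^{-\varphi+o(1)}$ rather than $e^H$. Here and below,
\[
\varphi:=\frac{1+\sqrt5}2,\qquad \gamma:=2-\varphi=\frac{3-\sqrt5}2 .
\]

\subsection{Definitions and basic facts}

\paragraph{The dynamics.} Let $J\in(0,\infty]$ and $p(z)=1/(1+e^{-z})$. Each site has a Poisson clock of rate one, whose rings carry independent uniform marks in $(0,1)$. At a ring of $v$ with mark $U$, the spin at $v$ becomes $+1$ if
\[
U\le p\big(2h_v+2J(\sigma(v-1)+\sigma(v+1))\big),
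\]
and $-1$ otherwise, with the convention $\infty\cdot0=0$. The initial spins $\sigma_0(v)$ are IID, independent of the rest, and equal to $+1$ with probability $\rho\in(0,1)$. We write $\p$ for the full law, $\bP$ for the law given $(h,\sigma_0)$, and $\langle\cdot\rangle$ for the expectation under $\bP$. Constants $c,C$ may depend on $\mu$ and $\rho$, but not on $t$ or $J$.

The update rule is increasing in $\sigma$ and in $h$. Our assumptions are preserved when all spins and fields change sign, so we often treat one sign only.

There is a \emph{wall} at \emph{position} $x$ if $\sigma(x)\ne\sigma(x+1)$. Its type is $+-$ or $-+$. A ring at $v$ is \emph{exceptional} if $U\le p(2h_v-4J)$ or $U>p(2h_v+4J)$. The other rings act as if $J=\infty$ and create no wall. We note that
\begin{equation}\label{eq:exc}
\text{exceptional rings at $v$ occur at rate at most }2e^{2|h_v|-4J}.
\end{equation}

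\paragraph{The landscape.} For an interval of positions $I=[a,b]$, let
\[
D(I)=\max_{a\le x\le y\le b}(V_x-V_y)
\]
be its largest drop. We call $I$ \emph{ascending} if $V_a\le V\le V_b$ on $I$. Its \emph{height} is then $H(I)=V_b-V_a$, and the \emph{margin} in $I$ of a site $v\in(a,b]$ is
\[
\min\Big\{\min_{[v,b]}V-V_a,\ \ V_b-\max_{[a,v-1]}V\Big\}.
\]
An interval is \emph{descending} if it is ascending for $-V$. In that case $D$, $H$ and margins are computed with $-V$.

A position $u$ is an \emph{$r$-maximum} if there are $x<u<y$ such that $V<V_u$ on $[x,u)$, $V\le V_u$ on $(u,y]$, and $V_x,V_y\le V_u-r$. An \emph{$r$-minimum} is an $r$-maximum of $-V$. The two kinds alternate. The intervals between consecutive $r$-extrema are the \emph{$r$-stretches}. They are alternately ascending and descending, with $D<r\le H$. The \emph{Fisher configuration} $s^{(r)}$ equals $+1$ on $(a,b]$ for every ascending $r$-stretch $[a,b]$, and $-1$ elsewhere. Let $\nu(r)$ be the probability that $0$ is an $r$-extremum.

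\begin{fact}[{\cite[Section 2]{Co}}]\label{fact}
The successive $r$-stretches to the right of the origin are independent, and those of the same orientation have the same law. Let $T^\downarrow$ and $T^\uparrow$ be the first times at which $(V_x)_{x\ge0}$ completes a drop, respectively a rise, of size at least $r$. Then $\nu(r)=2/\E[T^\downarrow+T^\uparrow]$. For large $r$, these times and the lengths of the stretches have exponential tails on the scale $r^2$.
\end{fact}

We use two standard estimates freely. The walk $V$ reaches $(-\infty,-x]$ before $[y,\infty)$ with probability $(y+O(1))/(x+y)$ (gambler's ruin). It stays in an interval of length $r\ge1$ for $n$ steps with probability at most $Ce^{-cn/r^2}$.

\begin{lemma}\label{lem:geo}
Let $I=[a,b]$ be ascending, with $H>D$.
\begin{enumerate}
\item[(i)] Every site has margin at most $H-D$, and some site has margin at least $(H-D)/2$.
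\item[(ii)] If $D<r\le H$ and $v$ has positive margin, then $s^{(r)}(v)=+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A drop either starts in $[a,v-1]$ or ends in $[v,b]$, which gives the first claim. For the second, take the first $v$ with $V_v>V_b-(H-D)/2$.

(ii) Let $y>b$ be the first time at which the walk started at $a$ completes a drop of size at least $r$. The leftmost maximizer $u^*$ of $V$ on $[a,y]$ is an $r$-maximum, and $u^*\ge v$. Every $u\in[v,u^*]$ has $V_u>V_a$. If such a $u$ were an $r$-minimum, $[a,u]$ would therefore contain a drop of size at least $r$, which is impossible. So the first $r$-extremum in $[v,\infty)$ is a maximum.
\end{proof}

\begin{lemma}\label{lem:nu}
As $r\to\infty$, $\nu(r)=4\vartheta^2/(r+o(\log r))^2$.
\end{lemma}

\begin{proof}
Put $T=T^\downarrow$, $\bar V_x=\max_{[0,x]}V$ and $d_x=\bar V_x-V_x$. Since $d_x^2=(d_{x-1}-2h_x)^2-(\bar V_x-\bar V_{x-1})^2$, optional stopping gives
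\[
4\vartheta^2\E T=\E d_T^2+\E\sum_{x=1}^T(\bar V_x-\bar V_{x-1})^2 .
\]
Let $Z=\max_{1\le x\le T}|2h_x|$. By Wald's identity, $\E e^{cZ}\le C_cr^2$ for every $c$, so $\|Z\|_2=o(\log r)$. Now $r\le d_T\le r+Z$, the sum is at most $Z\bar V_T$, and $\|\bar V_T\|_2\le Cr$ by Doob's inequality. Hence $4\vartheta^2\E T=r^2+o(r\log r)$. The same holds for $T^\uparrow$.
\end{proof}

\subsection{Theorems}

\subsubsection{The configuration at time $t$}

\begin{theorem}\label{th:config}
Assume \eqref{eq:mu}. For all $t$ and $J\in(0,\infty]$ such that $\gG=\min(\log t,4J)\ge2$,
\[
\p\big[\sigma_t(0)\ne s^{(\gG)}(0)\big]\le C\,\frac{(\log\gG)^3}{\gG}.
\]
\end{theorem}

By ergodicity, the left-hand side is also the almost sure density of the sites where the two configurations differ. Note that $s^{(\gG)}$ depends neither on the initial condition nor on $\rho$.

Let $\cN(t)=\p[\sigma_t(0)\ne\sigma_t(1)]$ be the density of walls.

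\begin{theorem}\label{th:scaling}
Assume \eqref{eq:mu}, and let $(t,J)$ vary so that $\gG\to\infty$. Then
\[
\cN(t)\sim\frac{4\vartheta^2}{\gG^2},\qquad \E[h_0\sigma_t(0)]\sim\frac{4\vartheta^2}{\gG}.
\]
Moreover, put $L=\gG^2/(4\vartheta^2)$ and let $t_1,\dots,t_k$ satisfy $\gG(t_i)/\gG\to u_i\in(0,\infty)$. The path $V_{\lfloor L\cdot\rfloor}/\gG$ and the point processes of walls at times $t_1,\dots,t_k$, with positions divided by $L$, converge jointly in law. The limit is a two-sided standard Brownian motion together with its sets of $u_i$-extrema.
\end{theorem}

\subsubsection{Persistence}

We consider the probabilities of three events:
\begin{itemize}
\item $\Pi_{\rm spin}(t)$: the spin at $0$ does not flip during $[0,t]$;
\item $\Pi_{\rm mag}(t)$: the local magnetization $\langle\sigma_s(0)\rangle$ keeps its sign for $s\in[0,t]$;
\item $\Pi_{\rm dom}(t)$: the initial domain of $0$ has a descendant at time $t$.
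\end{itemize}
The last event means that some nearest-neighbour path $(v_s)_{s\le t}$ started at $0$ satisfies $\sigma_s(v_s)=\sigma_0(0)$ for all $s\le t$.

\begin{theorem}\label{th:pers}
Assume \eqref{eq:mu} and fix $\lambda<4$. For large $t$, uniformly in $J\in(0,\infty]$ with $t\le e^{\lambda J}$,
\[
\Pi_{\rm spin}(t)\asymp(\log t)^{-2},\qquad
\Pi_{\rm mag}(t)\asymp\Pi_{\rm dom}(t)\asymp(\log t)^{-(3-\sqrt5)/2},
\]
where $\asymp$ means that the ratio lies between two positive constants.
\end{theorem}

\subsubsection{The second term of the growth law}

\begin{theorem}\label{th:second}
Assume \eqref{eq:mu} and fix $\lambda<4$. As $t\to\infty$, uniformly in $J\in(0,\infty]$ with $t\le e^{\lambda J}$,
\[
\cN(t)=\frac{4\vartheta^2}{\big(\log t+(\varphi+o(1))\log\log t\big)^2}.
\]
\end{theorem}

\subsection{Consequences and links with the existing literature}

Neveu and Pitman \cite{NP} proved that the $1$-extrema of Brownian motion form a stationary renewal process. The spacings have Laplace transform $1/\cosh\sqrt{2s}$ and mean $1$, and the heights have mean $2$. By Theorem \ref{th:scaling}, the rescaled domain lengths are asymptotically independent with that law. The theorem also gives the mean energy density $\E[h_0\sigma_t(0)]-2J\cN(t)$, in the convention of \cite{Co}. For $t\ge e^{4J}$ it is equivalent to $\vartheta^2/(2J)$, the equilibrium value found there.

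\begin{corollary}[Aging]\label{cor:aging}
If $\gG(t)\to\infty$ and $\gG(t')/\gG(t)\to u\in(0,1]$, then
\[
\E[\sigma_{t'}(0)\sigma_t(0)]\longrightarrow\tfrac43u-\tfrac13u^2 .
\]
\end{corollary}

\begin{proof}
Let $k(x)$ be the number of changes of orientation of the Brownian $r$-stretch containing $0$, as $r$ runs through $[1,x]$. Cheliotis \cite{Ch} proved that for $|z|<1$,
\[
\E z^{k(x)}=c_+x^{\lambda_+}+c_-x^{\lambda_-},\qquad \lambda_\pm=\tfrac12\big(-3\pm\sqrt{5+4z}\big),
\]
where $c_++c_-=1$ and $c_+\lambda_++c_-\lambda_-=(z-1)/3$. By the convergence of spins shown in Section \ref{sec:scaling}, our limit is $\E(-1)^{k(1/u)}$. Let $z\to-1$.
\end{proof}

The convergence in Theorem \ref{th:config}, Theorem \ref{th:scaling}, Corollary \ref{cor:aging} and the exponents in Theorem \ref{th:pers} are all predicted in \cite{FLM98,FLM01}. The exponents are measured there against the domain length $(\log t)^2$, so they read $1$ and $(3-\sqrt5)/4$. To our knowledge none of these predictions had been proved, and we have not seen the correction of Theorem \ref{th:second} predicted. It is the dynamical counterpart of the constant $\kappa$ studied in \cite{CGGH,Co}. Unlike $\kappa$, it diverges, and its coefficient does not depend on $\mu$. We do not treat the predictions of \cite{FLM01} on response functions or on fields with nonzero mean.

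The closest rigorous works concern one or two walkers. For a single Sinai walk, localization is proved in \cite{Si}, aging in \cite{DGZ}, and the link between low eigenvalues and $r$-extrema in \cite{BF}. Lemma \ref{lem:few} uses a crude form of that link. Ferreira \cite{Fe} studied the survival of one domain in a related voter model with random bias. The exponent $\gamma$ first appeared in Fisher's analysis of the transverse field chain \cite{Fi}. For the Brownian landscape it is the case $z=0$ of the formula above, and Devulder \cite{De} transferred it, with an $o(1)$ error, to additive functionals of Sinai's walk. The exploration in Section \ref{sec:pers} is a version of an algorithm of Dalang and Walsh \cite{DW} (see also \cite{DM}). We analyse it with a martingale in the style of Az\'ema and Yor \cite{AY}.

\subsection{Structure of the paper}

Section \ref{sec:tools} contains the dynamical estimates. Its main result, Proposition \ref{prop:inv}, shows that annihilation does not leave the deep stretches without a domain. Theorems \ref{th:config} and \ref{th:scaling} follow in Section \ref{sec:first}. Section \ref{sec:pers} proves Theorem \ref{th:pers}. Section \ref{sec:second} uses those persistence estimates to find the lifetime of a domain, and proves Theorem \ref{th:second}.

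We write $W_n=[-n-1,n]$ for the positions adjacent to the sites $|v|\le n$. An event has \emph{overwhelming probability} if its complement has probability $O(\gG^{-k})$ for every $k$. The \emph{oscillation} of $V$ on an interval is its maximum minus its minimum.

\section{Motion of domains and walls}\label{sec:tools}

\subsection{A single domain}

Fix $I=[a,b]$, and put $\ell=b-a+1$ and $M=\max_{a<v\le b}|2h_v|$. Run the dynamics with $J=\infty$ on the sites $(a,b]$, with all other spins frozen to $-1$, starting from a single plus domain. The plus sites form an interval $(x,y]$ until they disappear. We call this process $\eta^I$, and we write $\eta^{I,v}$ when it starts from the single site $v$. It \emph{fills} $I$ when it visits the state $(x,y)=(a,b)$.

All these processes use the same clocks and marks. By monotonicity, $\eta^I$ increases with $I$ and with its initial state. If $\sigma$ is $+1$ on $\eta^I$ at some time, this remains true until the next exceptional ring in $I$.

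The \emph{energy} of a state $z=(x,y)$ is $E(z)=V_y-V_x$. A move $z\to z'$ of one wall by one step has rate $p(E(z')-E(z))$. A one-site domain jumps to the empty state $\dagger$ at rate $1$. So $\eta^I$ is the walk with reversible weights $e^E$ on an electrical network, stopped at $\dagger$. The edge $zz'$ has resistance $e^{-E(z)}+e^{-E(z')}$, and the edge from the site $v$ to $\dagger$ has resistance $e^{-2h_v}$. We denote effective resistance by $\mathcal R$ (see \cite[Chapter 2]{LP}). The effective conductance between $(a,b)$ and $\dagger$ is
\begin{equation}\label{eq:cap}
\cC(I)=\sum_{a<v\le b}e^{2h_v}\,\bP[\eta^{I,v}\text{ fills }I].
\end{equation}

\begin{lemma}\label{lem:one}
Let $\eta^I$ start from $z$.
\begin{enumerate}
\item[(a)] If a path of states of energy at least $q$ joins $z$ to $z'$, the process dies before visiting $z'$ with probability at most $\ell^2e^{(M-q)/2}$.
\item[(b)] We have $\bP[\eta^I_s=z']\le e^{E(z')-E(z)}$. The probability of being reduced to one site by time $s$ is at most $(1+2s)\ell e^{M-E(z)}$.
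\item[(c)] The mean hitting time of a set $A\ni\dagger$ is at most $\sum_{z'}e^{E(z')}\mathcal R(z',A)$. In particular, the mean time until the process dies or its right wall reaches $b$ is at most $\ell^3e^{D(I)}$. If $I$ is ascending, the same bound holds for the time until it dies or fills $I$.
\item[(d)] If $z=(a,b)$, the process dies by time $s$ with probability at most $s\,\cC(I)e^{-E(z)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) As a function $f$ of the starting point, this probability minimizes the Dirichlet form under the conditions $f(\dagger)=1$ and $f(z')=0$. Comparison with the indicator of $\dagger$ bounds the form by $\ell e^M$. The path can be taken simple, so its resistance is at most $\ell^2e^{-q}$. Cauchy--Schwarz gives $f(z)^2\le\ell^3e^{M-q}$.

(b) The first bound follows from reversibility. It implies that jumps into one-site states occur at mean rate at most $2\ell e^{M-E(z)}$.

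(c) The mean time spent at $z'$ before hitting $A$ is largest when the process starts at $z'$, and then equals $e^{E(z')}\mathcal R(z',A)$. From $z'$, move the right wall to $b$ and then, if $I$ is ascending, the left wall to $a$. The energy stays at least $E(z')-D(I)$. So each of the at most $\ell^2/2$ terms is at most $2\ell e^{D(I)}$.

(d) While the process is at $(a,b)$, excursions that end at $\dagger$ start at rate $\cC(I)e^{-E(z)}$.
\end{proof}

\subsection{Counting walls}

For any $J$, a wall of type $+-$ obeys the following rule until it is annihilated. From $y$, it moves right at a ring of $y+1$ with $U\le p(2h_{y+1})$, and left at a ring of $y$ with $U>p(2h_y)$. This rule defines the \emph{free walk}, which is reversible for the weights $e^{V}$. The edge $(y-1,y)$ has resistance $e^{-V_{y-1}}+e^{-V_y}$. For walls of type $-+$, replace $V$ by $-V$.

\begin{lemma}\label{lem:few}
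Let $I,\ell,M$ be as above, and let $\mathcal U\subset I$ have $k$ points. Suppose that each $y\in I$ is joined to $\mathcal U$ by an interval on which $V\ge V_y-D$. Then, from any configuration, the probability that $k+1$ walls of type $+-$ survive and stay in $I$ during $[0,T]$ is at most
\[
4^\ell\exp\big(\ell^2M-Te^{-D}/(2\ell^2)\big).
\]
\end{lemma}

\begin{proof}
Such walls are at mutual distances at least $2$, so they use different clocks. It is therefore enough to bound the probability that $k+1$ independent free walks, reflected in $I$, do not meet.

As in Lemma \ref{lem:one}(c), the mean hitting time of $\mathcal U$ is at most $2\ell^2e^D$. So the lowest eigenvalue of the walk killed on $\mathcal U$ is at least $e^{-D}/(2\ell^2)$. By the min-max principle, the same is true of $\lambda_{k+1}$, where $0=\lambda_1\le\lambda_2\le\cdots$ are the eigenvalues of the reflected walk.

By the Karlin--McGregor formula \cite{KM}, the probability of going from $(y_i)$ to $(y_i')$ without meeting is the corresponding minor of order $k+1$ of the transition matrix. Symmetrizing the matrix changes this minor by a factor at most $e^{\ell^2M}$. The minors of the symmetrized matrix are bounded by $e^{-T(\lambda_1+\dots+\lambda_{k+1})}$. There are at most $4^\ell$ choices of $(y_i)$ and $(y'_i)$.
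\end{proof}

\subsection{Invasion of a stretch}

\begin{proposition}\label{prop:inv}
For integers $n,q\ge1$, let $\cD(n,q)$ be the event that the following statements hold, together with their versions with all signs reversed.
\begin{enumerate}
\item[(i)] $|2h_v|\le q$ for $|v|\le n$.
\item[(ii)] If $I\subset W_n$ is ascending and the site $0$ has margin at least $q^3$, there are sites $v<0<v'$, initially $+1$, such that $\eta^{I,v}$ and $\eta^{I,v'}$ both fill $I$ by time $e^{D(I)+q}$.
\item[(iii)] If $I=[a,b]\subset W_n$ has $a=-1$ or $b=0$, and $V_b-V_a\ge q^3$, there is a site $v$, initially $+1$, such that $\eta^{I,v}$ reaches the site $0$ by time $e^{D(I)+q}$.
\end{enumerate}
This event depends only on the fields, initial spins and clocks of the sites $|v|\le n$, and $\p[\cD(n,q)^c]\le Cn^7e^{-cq}$.
\end{proposition}

\begin{proof}
We may assume that $q$ is large. Fix a position $w$, and define its ladder points to the left:
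\[
w_0=w,\qquad w_{i+1}=\max\{x<w_i:V_x<V_{w_i}\}.
\]
They cut the field into IID pieces, whose length exceeds $k$ with probability $O(k^{-1/2})$. A \emph{block} is a union of $q$ consecutive pieces. Fix $c_1\in(0,1)$ smaller than $\E[V_{w_0}-V_{w_1}]$. Call a block $B=[x,y]$ \emph{fertile} if $V_y-V_x\ge c_1q$, $\sigma_0(x+1)=+1$, and $\eta^{B,x+1}$ fills $B$.

We claim that a block is fertile with probability at least some $c>0$ independent of $q$. List its ladder points from the left as $x_0<x_1<\cdots$, and extend the pieces to an infinite IID sequence. Let $\eps_i$, for $i\ge1$, be the $\bP$-probability that the process in $[x_0,x_{i+1}]$ started at $(x_0,x_i)$ dies before filling. Define $\eps_0$ in the same way, starting from the site $x_0+1$. Each $\eps_i$ is less than $1$.

By Borel--Cantelli and the law of large numbers, almost surely for all large $i$ we have $x_{i+1}-x_0\le i^4$, $V_{x_i}-V_{x_0}\ge c_1i$, and $|2h|\le\log^2i$ on $(x_0,x_{i+1}]$. Since $V\ge V_{x_i}$ on $[x_i,x_{i+1}]$, Lemma \ref{lem:one}(a) shows that $\sum_i\eps_i<\infty$ almost surely. By monotonicity and the strong Markov property, a block is fertile with probability at least
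\[
\rho\,\E\prod_{i\ge0}(1-\eps_i)-\p[V_{x_q}-V_{x_0}<c_1q].
\]
This proves the claim.

The $q$ blocks that form $[w_{q^2+1},w_1]$ are independent. So, outside an event of probability $Cne^{-cq}$, one of them is fertile for every $w\in W_n$, and $|2h_v|\le c_1q/2$ for all $|v|\le n$. We work on this event.

Let $I=[a,b]$ be as in (ii), and let $w$ minimize $V$ on $[0,b]$. Then $w_1\le-1$. Each ladder step lowers $V$ by at most $q/2$, while $V_w-V_a\ge q^3$. Hence the $q$ blocks lie in $I$. Let $B$ be a fertile one and $v$ its first site. When $\eta^{B,v}$ fills $B$, the process $\eta^{I,v}$ contains $B$. From the state $B$, move the right wall to $b$ and then the left wall to $a$. The energy is at least $c_1q$ during the first move, because the right end of $B$ is a ladder point. It is at least $q^3$ during the second, because of the margin.

Apply Lemma \ref{lem:one}(a) at the filling time of $B$, and sum over the at most $Cn^5$ choices of $(I,B,v)$. Outside an event of probability $Cn^7e^{-c_1q/4}$, the process $\eta^{I,v}$ fills $I$. By Lemma \ref{lem:one}(c) and Markov's inequality, outside an event of probability $Cn^6e^{-q}$, every $\eta^{I,v}$ has died or filled $I$ by time $e^{D(I)+q}$. This provides $v$. Reflecting the chain about the site $0$ provides $v'$.

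For (iii) with $b=0$, take $w=0$ and omit the second move. The case $a=-1$ follows by reflection.
\end{proof}

\section{Proof of Theorems \ref{th:config} and \ref{th:scaling}}\label{sec:first}

\subsection{Proof of Theorem \ref{th:config}}

We may assume that $\gG$ is large. Put $n=\lceil\gG^3\rceil$, $q=\lceil C_0\log\gG\rceil$ with $C_0$ large, $m=q^3$ and $r=\gG-m$. Then $\p[\cD(n,q)^c]\le1/\gG$.

\subsubsection*{First step: the landscape.}
Let $I^+=[0,y]$ and $I^-=[x,0]$ be the longest intervals of these forms on which $V$ has oscillation less than $r$. Let $\alpha^\pm$ be the minimum of $V$ on $I^\pm$. Outside an event of probability $C/\gG$, both intervals lie in the interior of $W_n$ and all steps there are at most $q$. The maximum on $I^\pm$ then lies in $[\alpha^\pm+r-q,\alpha^\pm+r)$.

The event $\alpha^+\le-z$ implies that the walk passes $-z$ before $r-z$. Conversely, when steps are at most $q$, it occurs if the walk passes $-z$ before $r-z-q$. Gambler's ruin gives $\p[\alpha^+\le-z]=1-z/r+O(q/r)$ for $0\le z\le r$. Since $\alpha^+$ and $\alpha^-$ are independent,
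\[
\p[|\alpha^+-\alpha^-|<4m]\le Cm/\gG .
\]
Suppose that $\alpha^+-\alpha^-\ge4m$; the other case is symmetric. Let $a$ minimize $V$ on $I^-$ and let $b$ maximize $V$ on $I^+$. Then $I=[a,b]$ is ascending, the site $0$ has margin at least $3m$, and
\begin{equation}\label{eq:DH}
D(I)<\gG-m,\qquad H(I)\ge\gG+2m .
\end{equation}
By Lemma \ref{lem:geo}, $s^{(\gG)}(0)=+1$.

\subsubsection*{Second step: the dynamics.}
By Proposition \ref{prop:inv} and \eqref{eq:exc}, up to an error $C/\gG$ there is a first time $\tau\le e^{\gG-m+q}\le t$ at which $\sigma=+1$ on $(a,b]$. We apply the strong Markov property at $\tau$ and freeze the spins outside $(a,b]$ to $-1$. This can only lower $\sigma_t(0)$.

If $4J>\gG+m$, then $t=e^\gG$. An exceptional ring occurs in $W_n$ before $t$ with probability at most $Cne^{-m}$. Every state that misses the site $0$ has energy at most $H(I)-m$. So by Lemma \ref{lem:one}(b), the domain is dead or misses $0$ at time $t$ with probability at most $Cn^2e^{q-m}$.

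If $4J\le\gG+m$, we use the reversibility of the dynamics with coupling $J$ on $(a,b]$. At any time, the probability of a configuration is at most its Gibbs weight divided by that of the all-plus configuration. For the all-minus configuration this ratio is $e^{4J-H(I)}\le e^{-m}$. For plus domains $(x_1,y_1],\dots,(x_k,y_k]$, it is
\[
\exp\Big(-(V_{x_1}-V_a)-(V_b-V_{y_k})+\sum_{i<k}(V_{y_i}-V_{x_{i+1}}-4J)\Big)\le e^{-m(k-1)},
\]
by \eqref{eq:DH}. If $k=1$ and the domain misses $0$, the ratio is at most $e^{-m}$. Summing, $\sigma_t(0)=-1$ has probability at most $Cn^4e^{-m}$. \qed

\subsection{Proof of Theorem \ref{th:scaling}}\label{sec:scaling}

\subsubsection*{Upper bound on the density.}
Let $q=\lceil\log^2\gG\rceil$, $r=\gG-q^3$ and $T=e^{r+q}\le t$. By \eqref{eq:exc}, the walls created during $[t-T,t]$ have density at most $CTe^{-4J}=o(\gG^{-2})$. By stationarity, we may count the other walls according to their position at time $t-T$.

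Consider those of type $+-$ that start in $[0,\gG^4]$, and put $I=[-\gG^3,\gG^4+\gG^3]$. With overwhelming probability, on each of the two added segments $V$ falls by $2\gG$ from some $y$ to some $y'$ further out. By reversibility, a free walk goes from $y$ to $y'$ within time $T$ with probability at most $2Te^{-2\gG}$. So these walls stay in $I$ with overwhelming probability. Apply Lemma \ref{lem:few} with $D=r$, taking for $\mathcal U$ the endpoints of $I$ and the $r$-maxima in $I$. With overwhelming probability at most $|\mathcal U|$ of the walls survive. The type $-+$ is symmetric, so
\begin{equation}\label{eq:upper}
\cN(t)\le(1+o(1))\nu(r)=(1+o(1))\,4\vartheta^2/\gG^2 .
\end{equation}

\subsubsection*{Conclusion.}
By the theorems of Donsker and Skorokhod, we may assume that $V_{\lfloor L\cdot\rfloor}/\gG$ converges locally uniformly to a Brownian motion $B$. A fixed $x\in\R$ almost surely has positive margin in a $u_i$-stretch of $B$ with $D<u_i<H$. These strict inequalities pass to the approximating walks. By Lemma \ref{lem:geo} and Theorem \ref{th:config}, $\sigma_{t_i}(\lfloor Lx\rfloor)$ converges in probability to the orientation of that stretch.

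Fix a bounded real interval. Let $X$ be the number of rescaled walls it contains at time $t_i$, and $X_B$ the number of $u_i$-extrema of $B$ it contains. By the above, $(X_B-X)^+\to0$ in probability, hence in $L^1$. By \eqref{eq:upper} and \cite{NP}, $\limsup\E X\le\E X_B$. So $X\to X_B$ in $L^1$. This proves the convergence of the point processes and the asymptotics of $\cN(t)$.

Finally, $Y=\gG^{-1}\sum_{1\le v\le L}2h_v\sigma_t(v)$ is the signed sum of the increments of $V/\gG$ over the domains in $[0,L]$. It converges to the corresponding sum for $B$ on $[0,1]$, whose mean is $2$ by \cite{NP} and the ergodic theorem. The increments of size at most $1$ contribute at most the number of domains, which is uniformly integrable. The others contribute at most the oscillation of $V/\gG$ times the maximal number of disjoint subintervals with an increment of size larger than $1$. Both factors have bounded moments. Hence $\E Y\to2$, which means $\E[h_0\sigma_t(0)]\sim\gG/L$. \qed

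\section{Proof of Theorem \ref{th:pers}}\label{sec:pers}

From now on $t\le e^{\lambda J}$. Thus $\gG=\log t$ and $te^{-4J}\le t^{-c}$.

\subsection{Heuristic}

A domain of energy $G$ lives for a time of about $e^G$. During this time its walls can cross barriers lower than $G$, and each crossing may raise $G$. The domain is lost when both walls face a barrier higher than $G$. We study this growth rule with the threshold $G$ replaced by $G\pm\sqrt G$. The change is large enough to absorb all polynomial prefactors, and small enough to alter the probability of success only by a constant factor.

\subsection{Exploration of the landscape}

Fix a window $W_n$ and an initial level $G_0$. The walks
\[
R_1(k)=V_{n+k}-V_n,\qquad R_2(k)=V_{-n-1}-V_{-n-1-k}
\]
are independent and have the same law. We reveal them one step at a time. At any moment, let $\bar R_i$ be the maximum of the revealed part of $R_i$, and put
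\[
d_i=\bar R_i-R_i,\qquad G=G_0+\bar R_1+\bar R_2 .
\]
In the \emph{strict} exploration, walk $i$ is \emph{blocked} when $d_i\ge G-\sqrt G$. In the \emph{lenient} exploration, it is blocked when $d_i\ge G+\sqrt G$. At each step we advance a walk that is not blocked, the first one if there is a choice. The exploration is \emph{stuck} when both are blocked.

\emph{Stage $j$} is the period during which $2^j\le G<2^{j+1}$. We \emph{abort} the exploration if stage $j$ reveals a step larger than $2^{j/4}$ in absolute value, or lasts $8^j$ steps. The exploration \emph{reaches} $K$ if $G\ge K$ occurs before it is stuck or aborted. The \emph{one-sided} explorations are defined in the same way with a single walk.

During stage $j$ each walk stays in an interval of length $8\cdot2^j$. So, given the past, the stage has mean duration at most $C4^j$, and it is aborted with probability at most $C\exp(-c2^{j/4})$.

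\begin{lemma}\label{lem:expl}
Let $G_0$ be large and $K\ge G_0$. The strict and the lenient explorations reach $K$ with probability $\asymp(G_0/K)^\gamma$. Conditionally on doing so, they use at most $CK^2$ steps on average. The one-sided explorations reach $K$ with probability $\asymp G_0/K$.
\end{lemma}

\begin{proof}
Define
\[
F(G,d_1,d_2)=(2-\gamma)G^\gamma-(1-\gamma)G^{\gamma-1}(d_1+d_2)-\gamma G^{\gamma-2}d_1d_2 .
\]
This function is affine in each $d_i$. Since $\gamma^2-3\gamma+1=0$, we have $\gamma(2-\gamma)=1-\gamma$ and $(1-\gamma)^2=\gamma$. These identities give
\[
\partial_GF(G,0,d_2)=-\partial_{d_1}F(G,0,d_2).
\]
A step $z$ of the first walk replaces $d_1$ by $(d_1-z)^+$ and raises $G$ by $\Delta G=(z-d_1)^+$. So, as long as $d_2\le2G$, it changes $F$ by
\begin{equation}\label{eq:step}
-z\,\partial_{d_1}F+O\big(G^{\gamma-2}(\Delta G)^2\big).
\end{equation}
The first term is a martingale increment. The second walk is symmetric.

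In stage $j$, before an abortion, we have $d_i\le G+2\sqrt G$ and the following estimates.
\begin{itemize}
\item At the start of the stage one $d_i$ vanishes, so $F\asymp2^{j\gamma}$.
\item If the exploration gets stuck, then $d_i=G+O(\sqrt G)$ for both $i$. As $F(G,G,G)=0$, this gives $F=O(2^{j\gamma-j/2})$.
\item Over the stage, $\sum(\Delta G)^2\le C2^{5j/4}$. So the errors in \eqref{eq:step} add up to $O(2^{j\gamma-j/2})$.
\end{itemize}
At an abortion with last step $z$, both $F$ and the errors are $O(2^{j\gamma}(1+z^2))$. This contributes $O(2^{j\gamma-j/2})$ in expectation.

Let $f_j$ be the expectation of $F$ at the start of stage $j$, restricted to the event that this stage starts. Optional stopping gives $f_{j+1}=f_j(1+O(2^{-j/2}))$. Hence $f_j\asymp G_0^\gamma$, and stage $j$ starts with probability $\asymp(G_0/2^j)^\gamma$.

The same argument applies from any state at the start of a stage. So the duration of stage $j$, restricted to the event of reaching $K$, has expectation at most $C(G_0/2^j)^\gamma4^j(2^j/K)^\gamma$. Summing over $j$ gives the second claim. For one walk, repeat the proof with the martingale $F=G-d_1$ and with $1$ in place of $\gamma$.
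\end{proof}

\begin{lemma}\label{lem:stuck}
Let $G_0$ be large, and suppose that $V$ has oscillation at most $G_0$ on $W_n$. As long as the lenient exploration is not aborted, $V$ has oscillation at most $4G$ on the explored interval. If the exploration gets stuck, this interval is descending, and the site $0$ has margin at least $\sqrt G$ in it.
\end{lemma}

\begin{proof}
The first claim follows from $d_i\le G+2\sqrt G$. The first walk is blocked exactly when $R_1\le-G_0-\bar R_2-\sqrt G$, and this threshold decreases with time. So when the exploration is stuck, the last value of $R_1$ is its lowest one. The corresponding value of $V$ lies at least $\sqrt G$ below all explored values at positions up to $n$. The left end is symmetric.
\end{proof}

\subsection{Lower bounds}\label{sec:low}

Choose $c_0$ with $\p[c_0\le2h_0\le1/c_0]>0$, and then a large constant $n$. Let $\mathcal B$ be the event that $c_0\le2h_v\le1/c_0$ for all $|v|\le n$. We assume that $\mathcal B$ holds and that these sites are initially $+1$. This costs a constant factor.

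\subsubsection*{Magnetization and domain.}
Run the strict exploration with $G_0=V_n-V_{-n-1}$. It reaches $2\gG$ with probability at least $c\gG^{-\gamma}$, and we assume that it does. Put $I_0=W_n$. Each time one of the walks sets a strict record, move the corresponding endpoint to that record. This gives intervals $I_k=[a_k,b_k]$, and $G_k=V_{b_k}-V_{a_k}$ runs through the successive values of $G$.

Every position crossed between two records was left while its walk was not blocked. By induction, $I_{k+1}$ is ascending and $D(I_{k+1})\le G_k-\sqrt{G_k}$. Moreover, the states on the way from $I_k$ to $I_{k+1}$ have energy at least $\sqrt{G_k}$.

Stage $j$ has at most $8^j$ records, and its intervals have $\ell\le C8^j$ and $M\le2^{j/4}$. So the errors of Lemma \ref{lem:one}(a) have a small sum when $n$ is large. By monotonicity, for every $k$,
\begin{equation}\label{eq:grow}
\bP\big[\eta^{I_k}\text{ started from }I_0\text{ fills }I_k\big]\ge0.99 .
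\end{equation}
The same energy bound, together with $\mathcal B$, gives
\begin{equation}\label{eq:cover}
\sum_{y=a_k}^{-1}e^{V_y-V_{b_k}}+\sum_{x=0}^{b_k}e^{V_{a_k}-V_x}\le Cne^{-c_0n}+\sum_{j:\,2^{j+1}>G_0}C8^je^{-2^{j/2}}\le0.01 .
\end{equation}

Given $s\le t$, take the first $k$ with $G_k-\frac12\sqrt{G_k}\ge\log s$, and consider the process in \eqref{eq:grow}. If $k\ge1$, then $D(I_k)\le\log s-\frac12\sqrt{G_{k-1}}$. So by Lemma \ref{lem:one}(c), the process fills $I_k$ by time $s$ with probability at least $0.98$. This is trivially true if $k=0$.

By Lemma \ref{lem:one}(b), it then keeps at least two sites during a further time $s$, with probability at least $0.99$. Meanwhile its walls are reflected free walks started at $a_k$ and $b_k$. By their reversibility and \eqref{eq:cover}, at any given time they fail to enclose the site $0$ with probability at most $0.01$. An exceptional ring occurs in $I_k$ before $t$ with $\bP$-probability $o(1)$.

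Thus, for every $s\le t$, with $\bP$-probability at least $0.9$ the initial domain has a descendant containing $0$ at time $s$. This gives $\Pi_{\rm mag}(t),\Pi_{\rm dom}(t)\ge c\gG^{-\gamma}$.

\subsubsection*{Single spin.}
Run the two strict one-sided explorations, with $G_0=V_n-V_0$ on the right and $G_0=V_{-1}-V_{-n-1}$ on the left. With probability at least $c\gG^{-2}$ both reach $2\gG$, at positions $b$ and $a$. A position $y\ge n$ left during stage $j$ has $V_y\ge2^{j/2}$. Hence $\sum_{y=n}^be^{-V_y}\le0.01$.

Comparing resistances, a free walk of type $+-$ started at $n$ hits $0$ before $b$ with probability at most $0.02$. Started at $b$ and reflected there, it hits $0$ within time $t$ with probability at most $2te^{-2\gG}$. The left wall is symmetric. So with $\bP$-probability at least $1/2$, the process in $[a,b]$ started from $W_n$ contains the site $0$ throughout $[0,t]$, and there is no exceptional ring in $[a,b]$. Hence $\Pi_{\rm spin}(t)\ge c\gG^{-2}$.

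\subsection{Upper bounds}\label{sec:up}

By symmetry we take $\sigma_0(0)=+1$. For $n$ a power of $2$, put $q_n=\lceil n^{1/40}\rceil$. Let $\cG_n$ be the event that
\begin{itemize}
\item $\cD(n,q_n)$ holds and $\bP[\cD(n,q_n)]\ge0.9$;
\item $V$ has oscillation at least $n^{2/5}$ on each subinterval of $W_n$ of length $n/8$.
\end{itemize}
This event depends only on the sites $|v|\le n$, and $\p[\cG_n^c]\le Ce^{-n^c}$. Fix a large power of two $n_0$. Let $N$ be the largest $n>n_0$ for which $\cG_n$ fails, with $N=n_0$ if there is none.

On $\{N=n\}$, run the lenient exploration from $W_n$ with $G_0=n^2$. By $\cG_{2n}$, Lemma \ref{lem:stuck} applies. Stage $j$ takes place inside $W_{n'}$ with $n'=4\cdot8^j>n$. The event $\cG_{n'}$ prevents an abortion, and $q:=q_{n'}$ satisfies $q^3\le2^{j/4}$.

Suppose that the exploration gets stuck in stage $j$ with $G<\gG/5$. The explored interval $I$ is then descending, the site $0$ has margin at least $2^{j/2}$, and $s:=e^{D(I)+q}\le t$.

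\subsubsection*{Domain.}
By Proposition \ref{prop:inv}(ii), two minus domains that start on opposite sides of $0$ both fill $I$ by time $s$. In the absence of exceptional rings, a path of plus spins started at $0$ must stay between them. It therefore ends before the first of the two fillings. The probability of an exceptional ring within distance $C\gG^3$ of the origin before time $t$ is at most $C\gG^3t^{-c}$, which is negligible.

\subsubsection*{Magnetization.}
With $\bP$-probability at least $0.9-o(1)$, all spins of $I$ are $-1$ at some time before $s$. By Lemma \ref{lem:geo}, $H(I)-D(I)\ge2^{j/2}$. Lemma \ref{lem:one}(b) then shows that the minus domain is dead or misses $0$ at time $s$ with probability at most $C8^{2j}\exp(2q-2^{j/2})$. Hence $\langle\sigma_s(0)\rangle<0$.

\medskip

In both cases, persistence on $\{N=n\}$ forces the exploration to reach $\gG/5$, up to the negligible event above. The exploration is independent of $\cG_n$. So Lemma \ref{lem:expl} gives
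\begin{equation}\label{eq:sum}
\Pi_{\rm dom}(t)+\Pi_{\rm mag}(t)\le C\gG^3t^{-c}+C\sum_ne^{-n^c}(n^2/\gG)^\gamma\le C\gG^{-\gamma}.
\end{equation}

\subsubsection*{Single spin.}
On $\{N=n\}$, run the two lenient one-sided explorations with $G_0=n^2$. As before, they are not aborted. Suppose that the right one gets stuck at $b$ with $G<\gG/5$. Then $V_b\le V_{-1}-\sqrt G$, and $V$ has oscillation at most $4G$ on $[-1,b]$. By Proposition \ref{prop:inv}(iii), a minus domain reaches the site $0$ before time $t$. The left side is symmetric. So both explorations must reach $\gG/5$, which has probability at most $C(n^2/\gG)^2$. Summing as in \eqref{eq:sum} gives $\Pi_{\rm spin}(t)\le C\gG^{-2}$. \qed

\section{Proof of Theorem \ref{th:second}}\label{sec:second}

\subsection{Heuristic}

A domain that fills a stretch of height $H\approx\gG$ dies at a rate of about $\cC(I)e^{-H}$. The sum \eqref{eq:cap} has about $\gG^2$ terms, and by Section \ref{sec:pers} a fraction $\gG^{-\gamma}$ of them are of order one. So $\cC(I)\approx\gG^\varphi$, and the stretches that still carry a domain at time $t$ are those with $H\ge\gG+\varphi\log\gG$. To detect this shift we count walls up to an error $o(\gG^{-3})$.

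\medskip

In this section,
\[
q=\lceil\log^2\gG\rceil,\qquad m=q^3,\qquad r=\gG-m .
\]
The word \emph{stretch} means $r$-stretch. A stretch is \emph{critical} if its height is at most $\gG+m=r+2m$.

\subsection{The conductance of a stretch}

\begin{lemma}\label{lem:capup}
Let $I$ be the stretch containing the site $0$. Then
\[
\p\big[I\text{ is ascending and critical, and }\eta^{I,0}\text{ fills }I\big]\le Cm\,\gG^{-1-\gamma}.
\]
\end{lemma}

\begin{proof}
With overwhelming probability $I$ has $\ell\le\gG^3$ and $M\le q$. By Lemma \ref{lem:one}(b), a domain that has filled $I$ then survives for a time $e^{\gG/2}$ with probability at least $1/2$. Up to a factor $2/\rho$, it is therefore enough to bound the probability that $I$ is ascending and critical, that $\sigma_0(0)=+1$, and that for $J=\infty$ the initial domain of $0$ has a descendant at time $e^{\gG/2}$.

By Section \ref{sec:up}, on $\{N=n\}$ this forces the lenient exploration to reach $\gG/10$. The values of $n$ with $n^2\ge\gG/10$ contribute a negligible amount. For the others, condition on the data in $W_n$ and on the exploration up to that moment. The explored interval has oscillation at most $\gG/2$. In view of \eqref{eq:sum}, it remains to show that $I$ is ascending and critical with conditional probability at most $Cm/\gG$.

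Let $A$ be the maximum of $V$ from $0$ rightwards, up to the first drop of size $r$. Let $B$ be the minimum of $V$ from $-1$ leftwards, up to the first rise of size $r$ in that direction. These variables are conditionally independent. If $I$ is ascending and critical, then $H(I)=A-B\in[r,r+2m]$. In that case either the explored right part lies below $B+r$, or the explored left part lies above $A-r$. Otherwise the explored oscillation would be at least $r-2m$.

In the first case, condition also on $B$. After the right walk first reaches $[B+r,\infty)$, it must fall to $B+2m$ before exceeding $B+r+2m$. This has probability at most $Cm/r$. The second case is symmetric.
\end{proof}

For the lower bound we first find many useful sites in an interval of fixed length. Let $K$ be large and $L=\lceil C_1K^2\rceil$, with $C_1$ a large constant. Let $c_2$ be a small constant. An interval $Q$ of length $L$ is \emph{rich} if
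\begin{itemize}
\item $D(Q)\le K/4$;
\item there are at least $c_2K^\varphi$ sites $v$ with $h_v\ge0$ for which $\eta^{Q,v}$, with $\bP$-probability at least $c_2$, contains at some time a domain of energy at least $K$.
\end{itemize}

\begin{lemma}\label{lem:rich}
The constants can be chosen so that $\p[Q\text{ is rich}]\ge K^{-o(1)}$.
\end{lemma}

\begin{proof}
Both conditions are increasing in $h$. The first has probability bounded below, by Donsker's theorem. By Harris' inequality it suffices to treat the second.

For $v$ in the middle third of $Q$, translate the construction of Section \ref{sec:low} to $v$. Let $A_v$ be the event that $\mathcal B$ holds there and that the strict exploration reaches $K$ within $L/4$ steps. If $C_1$ is large, Lemma \ref{lem:expl} gives $\p[A_v]\asymp K^{-\gamma}$. On $A_v$, the single site $v$ grows into $I_0$ with probability bounded below. By \eqref{eq:grow}, $v$ is then one of the required sites. The number $X$ of sites where $A_v$ holds satisfies $\E X\asymp K^\varphi$.

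Fix a small $\alpha>0$, and let $u,v$ be at distance $d\ge K^\alpha$. Outside an event whose probability is smaller than any power of $K$, the following statements hold on $A_u\cap A_v$.
\begin{enumerate}
\item[(1)] The strict explorations from $u$ and from $v$ each reach $d^{1/2-\alpha}$ within $d/3$ steps.
\item[(2)] The oscillation of $V$ on $u+W_{2d}$ is at most $d^{1/2+\alpha}$.
\item[(3)] The lenient exploration from $u+W_{2d}$ with $G_0=d^{1/2+\alpha}$ is never aborted.
\end{enumerate}
Suppose that this lenient exploration gets stuck at level $G$. By Lemma \ref{lem:stuck}, it yields a descending interval $[x,y]$ of height at most $4G$. The intervals $I_k$ grown from $u$ cannot reach its ends. Indeed, the first one to contain $y$ would give $V_y>V_{a_k}$ with $a_k\in[x,y]$, and similarly for $x$. Hence $4G\ge K$, and the lenient exploration reaches $K/4$.

This event and the two events in (1) depend on disjoint sets of fields. So
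\[
\p[A_u\cap A_v]\le C\,d^{-2\gamma(1/2-\alpha)}\big(d^{1/2+\alpha}/K\big)^\gamma=CK^{-\gamma}d^{-\gamma/2+3\alpha\gamma}.
\]
The pairs with $d<K^\alpha$ contribute at most $CK^{\varphi+\alpha}$ to $\E X^2$. Therefore $\E X^2\le CK^{2\varphi+6\alpha\gamma}$. The Paley--Zygmund inequality gives $\p[X\ge\E X/2]\ge cK^{-6\alpha\gamma}$, and $\alpha$ is arbitrary.
\end{proof}

\begin{lemma}\label{lem:caplow}
Fix $\eps\in(0,1/10)$. With overwhelming probability, every ascending interval $I\subset[-\gG^4,\gG^4]$ with $H(I)-D(I)\ge\gG^{1-\eps}$ satisfies $\cC(I)\ge\gG^{\varphi-5\eps}$.
\end{lemma}

\begin{proof}
Take $K=\gG^{1-3\eps}$. Given a position $w$, let $w_1$ be the first position to its left with $V<V_w$. Put $Q_i=[w_i-L,w_i]$, and let $w_{i+1}$ be the first position to the left of $Q_i$ where $V$ is below its minimum on $[w_i-L,w]$. The fields in the $Q_i$ are IID copies of the field in a fixed interval. By Lemma \ref{lem:rich}, with overwhelming probability, for every $|w|\le\gG^4$ one of the first $\gG^\eps$ intervals is rich. We may also assume that on $[-2\gG^4,2\gG^4]$ all steps are at most $q$ and all intervals of length $L$ have oscillation at most $Kq$.

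By Lemma \ref{lem:geo}, some site $v$ has margin at least $\gG^{1-\eps}/2$ in $I=[a,b]$. Let $w$ minimize $V$ on $[v,b]$. From $w_i$ to $w_{i+1}$, the value of $V$ falls by at most $2Kq$. So the first $\gG^\eps$ intervals lie in $[a,v-1]$. Let $Q_i$ be a rich one.

From a domain of energy at least $K$ in $Q_i$, move the right wall to $b$ and then the left wall to $a$. The energy stays at least $3K/4$ during the first move, because $D(Q_i)\le K/4$ and $V\ge V_{w_i}$ on $[w_i,b]$. During the second move it is at least the margin of $v$. By Lemma \ref{lem:one}(a) and monotonicity, each of the $c_2K^\varphi$ sites fills $I$ with probability at least $c_2/2$. Now use \eqref{eq:cap} and $3\varphi<5$.
\end{proof}

\subsection{Counting the surviving domains}

Fix a small $\delta>0$, and put
\[
\eps=\delta/10,\qquad r_\pm=\gG+(\varphi\pm\delta)\log\gG .
\]
The \emph{intensity} of a stationary family of stretches is their mean number per site. We call the family \emph{sparse} if its intensity is $o(\gG^{-3})$.

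\subsubsection*{First step: critical stretches are isolated.}
Call a stretch \emph{rough} if $D>r-\gG^{1-\eps}$. Call it \emph{clean} if it is critical, its two neighbours are not critical, and none of the three is rough.

For an ascending stretch to start at $a$, the walk must rise by $r/2$ on each side of $a$ before going below $V_a$. This has probability $O(\gG^{-2})$. For the stretch to be rough, its first drop larger than $r-\gG^{1-\eps}$ must then be fully recovered before reaching size $r$. This costs a factor $O(\gG^{-\eps})$. For it to be critical, the walk must afterwards go from $[V_a+r,\infty)$ down to $V_a+2m$ without exceeding $V_a+r+2m$. This costs a factor $O(m/\gG)$.

So critical stretches have intensity $O(m\gG^{-3})$, rough ones $O(\gG^{-2-\eps})$, and those that are both $O(m\gG^{-3-\eps})$. By the independence in Fact \ref{fact}, the critical stretches that are not clean are sparse.

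Let $r\le r'\le r+2m$. Every $r'$-extremum is an $r$-extremum. An $r$-extremum whose two stretches have height at least $r'$ is an $r'$-extremum. The endpoints of a clean stretch of height less than $r'$ are not. Hence
\begin{equation}\label{eq:nur}
\nu(r')=\nu(r)-2\times\big(\text{intensity of clean stretches with }H<r'\big)+o(\gG^{-3}).
\end{equation}

\subsubsection*{Second step: barriers.}
There is at most one wall per position. So in computing $\cN(t)$ we may assume any event of overwhelming probability in a window of length $\gG^4$ around the position considered. We assume that in this window:
\begin{itemize}
\item there is no exceptional ring before $t$, and $|2h_v|\le\eps\log\gG$;
\item every stretch, and every run of consecutive critical stretches, has length at most $\gG^3$;
\item Proposition \ref{prop:inv} holds around every site, and Lemma \ref{lem:caplow} holds.
\end{itemize}

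Let $I$ be an ascending stretch that is clean or not critical. Then $H-D\ge2m$, so some site has margin at least $m$. Among the processes $\eta^{I,v}$ with $\sigma_0(v)=+1$, at least one fills $I$. We call the first to do so the \emph{barrier} of $I$. It is alive from time $0$. By Lemma \ref{lem:one}(b), with overwhelming probability it is still alive at time $e^{H-q}$. This exceeds $t$ if $I$ is not critical. Descending stretches have minus barriers. No wall can cross a living barrier.

Consider two non-critical stretches separated by exactly $j$ critical ones. We count the walls between their barriers at time $t$, using Lemma \ref{lem:few}. The following holds with overwhelming probability.
\begin{itemize}
\item There are at most $C(j+1)$ walls. For this take $D=r$, and let $\mathcal U$ be the set of endpoints of the $j+2$ stretches.
\item If $j=0$ there is exactly one wall. Say the first stretch is ascending. The walls alternate, and the first and the last are of type $+-$. Taking for $\mathcal U$ the common endpoint shows that only one wall of this type is left.
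\item If $j=1$ and the middle stretch $I$ is clean, there are two walls or none. Indeed, all three barriers are alive at time $T_*=\exp(r-\gG^{1-\eps}+q)$. The previous argument, with $D=r-\gG^{1-\eps}$, leaves exactly two walls at that time.
\end{itemize}
In the last case we say that $I$ is \emph{empty} if no wall is left at time $t$. Since the critical stretches that are not clean are sparse,
\begin{equation}\label{eq:Nt}
\cN(t)=\nu(r)-2\times\big(\text{intensity of empty clean stretches}\big)+o(\gG^{-3}).
\end{equation}

\subsubsection*{Third step: high stretches are not empty.}
If a clean stretch with $H\ge r_+$ is empty, its barrier has died by time $t$. By Lemma \ref{lem:one}(d), this has probability at most $\cC(I)\gG^{-\varphi-\delta}$. Use \eqref{eq:cap}, the bound $e^{2|h_v|}\le\gG^\eps$, stationarity and Lemma \ref{lem:capup}. Up to a negligible error, these stretches have intensity at most
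\[
C\gG^{-\varphi-\delta}\,\gG^\eps\,m\gG^{-1-\gamma}=Cm\gG^{-3-\delta+\eps}.
\]
So they are sparse.

\subsubsection*{Fourth step: low stretches are empty.}
Let $I=[a,b]$ be clean and ascending, with $H<r_-$. Let $\hat I=[\hat a,\hat b]$ be its union with its two neighbours. From time $T_*$ to time $t$, the plus domain between the two minus barriers evolves as $\eta^{\hat I}$. We bound the mean lifetime of this process with Lemma \ref{lem:one}(c).

From any state $z=(x,y)$ there is a path to $(a,b)$ or to $\dagger$ on which the energy stays at least $E(z)-r$. If $y\le a$, move the left wall to the right until the domain dies. If $x\ge b$, move the right wall to the left. Otherwise, move the right wall to $b$ and then the left wall to $a$. By the triangle inequality and Rayleigh's monotonicity,
\[
\mathcal R(z,\dagger)\le C\gG^3e^{r-E(z)}+1/\cC(I).
\]
In the first two cases $E(z)<r$. So the mean lifetime is at most
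\begin{equation}\label{eq:life}
C\gG^9e^r+\frac{e^H}{\cC(I)}\sum_{x=\hat a}^be^{V_a-V_x}\sum_{y=a}^{\hat b}e^{V_y-V_b}.
\end{equation}

Both sums are at most $\log^5\gG$ with overwhelming probability. To see this, start the walk at a fixed position $u$, in either direction. Whenever it is in $[V_u,V_u+5\log\gG]$, it goes below $V_u$ within $q$ steps with probability at least $c$. So with overwhelming probability it makes at most $q^2$ visits to this strip before going below $V_u$. A union bound over $u$ controls the first sum, and the second is symmetric.

By Lemma \ref{lem:caplow}, \eqref{eq:life} is at most $t\,\gG^{-\delta/3}$ for large $\gG$. By Markov's inequality, $I$ fails to be empty with probability at most $C\gG^{-\delta/3}$. Critical stretches have intensity $O(m\gG^{-3})$, so these failures are sparse.

\subsubsection*{Conclusion.}
Up to a sparse family, the empty clean stretches include all those with $H<r_-$ and none with $H\ge r_+$. Comparing \eqref{eq:nur} and \eqref{eq:Nt},
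\[
\nu(r_+)-o(\gG^{-3})\le\cN(t)\le\nu(r_-)+o(\gG^{-3}).
\]
Since $\delta$ is arbitrary, Lemma \ref{lem:nu} gives Theorem \ref{th:second}. \qed

\end{document}
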